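\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Complex Schr\"odinger operators in negative curvature:\\ real spectrum implies similarity to a self-adjoint operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\wM}{\widetilde M}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newenvironment{proof}{\par\medskip\noindent{\em Proof:}}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\noindent
{\bf Abstract}: We consider $-h^2\Delta_g+V$ on a compact manifold, where $V$ is a complex analytic potential and $g$ is a complex analytic metric near a negatively curved Riemannian one. We prove that the spectrum is real along a sequence $h\to0$ if and only if the operator is similar to a self-adjoint one, and that this happens exactly when all closed classical orbits have real actions.

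\tableofcontents

\section{Introduction and statement of results}

An operator on a manifold is $\mathcal{PT}$--symmetric if it commutes with the antilinear map $u\mapsto\overline{u\circ\kappa}$, for some involution $\kappa$. Its eigenvalues are then real or come in conjugate pairs. Since \cite{BB}, much work has gone into the cases where all of them are real. Caliceti, Graffi, Hitrik and Sj\"ostrand \cite{CGHS} addressed the question whether a real spectrum is always due to a similarity with a self-adjoint operator, and whether this can be decided from the classical flow. They settled it for elliptic quadratic operators, where Jordan blocks of the Hamilton map are the only obstruction. Here we settle it for an infinite-dimensional class of operators with chaotic classical flow, in every dimension $n\ge2$.

We use the notion of similarity of \cite{CGHS}. Two closed operators $\mathcal A_1,\mathcal A_2$ with discrete spectra are {\it similar} if there are $\mathcal A_j$--invariant subspaces $\mathcal S_j\subset\mathcal D(\mathcal A_j)$, containing all generalized eigenvectors, and a linear bijection $S:\mathcal S_1\to\mathcal S_2$ with $S\mathcal A_1=\mathcal A_2S$. Similar operators have the same spectrum \cite[Proposition 1.1]{CGHS}.

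\medskip\noindent
Let $(M,g_0)$ be a closed connected real analytic Riemannian manifold of dimension $n\geq2$, with negative sectional curvature. For small $\rho>0$, the points $\exp_x(iw)$, $w\in T_xM$, $|w|<\rho$, form a complex neighborhood $M_\rho$ of $M$. We write $\|\cdot\|_\rho$ for the supremum norm of holomorphic tensors on $M_\rho$. Such a tensor is called {\it real} if it is real on $M$. Every holomorphic tensor $g$ can be written $\Re g+i\Im g$, with $\Re g$ and $\Im g$ holomorphic and real in this sense.

Fix a small $\rho_0>0$. Let $V$ be a bounded holomorphic function on $M_{\rho_0}$, and let $g$ be a holomorphic symmetric $2$--tensor there, close to $g_0$. The operator
$$
P_h=-h^2\Delta_g+V,\qquad \mathcal D(P_h)=H^2(M),\quad h>0,
$$
is elliptic and has discrete spectrum in $L^2(M)$.

The classical quantities are the following. Let $\gamma$ run over the nontrivial conjugacy classes of $\Gamma=\pi_1(M)$, which we identify with the oriented closed geodesics of $g_0$, iterates included. Let $\ell_\gamma$ be the length of $\gamma$. For real $g$, let $L_\gamma(g)$ be the length of the closed $g$--geodesic in the class $\gamma$. We show in Section 2 that all the $L_\gamma$ extend holomorphically to a common ball around $g_0$. The {\it action} of $\gamma$ at a large energy $E$ is
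\begin{equation}\label{action}
S_\gamma(E)=E^{1/2}L_\gamma\big((1-V/E)g\big).
\end{equation}
For real data this is $\oint\xi\cdot dx$, taken along the closed orbit of energy $E$ in the class $\gamma$.

Finally, for a small real vector field $v$ we put $\phi_v(x)=\exp_x(iv(x))$. Its image $M_v$ is a totally real deformation of $M$.

\begin{theo}\label{main}
There are $\eps_0,C_0>0$ such that, if $\|g-g_0\|_{\rho_0}\le\eps_0$ and $\|V\|_{\rho_0}<\infty$, the following statements are equivalent.
\begin{itemize}
\item[\rm(i)] The spectrum of $P_h$ is real for a sequence of values $h\to0$.
\item[\rm(ii)] For every $h>0$, $P_h$ is similar to a self-adjoint operator.
\item[\rm(iii)] All the actions $S_\gamma(E)$ are real when $E$ is real and large.
\item[\rm(iv)] There is a real analytic vector field $v$, with $\|v\|_{C^3}\le C_0\eps_0$, such that $\phi_v^*g$ is a Riemannian metric and $\phi_v^*V$ is real.
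\end{itemize}
When they hold, $v$ is unique, and the similarity is analytic continuation from $M$ to $M_v$. When they fail, some fixed compact subset of $\C\setminus\R$ contains at least $1/(Ch)$ eigenvalues of $P_h$, for all small $h$.
\end{theo}

There is no symmetry or genericity assumption, and $V$ need not be small. Two special cases are worth stating. The first is obtained with $V=0$, and concerns a single operator. The second is obtained with $g=g_0$, which forces $v=0$.

\begin{cor}\label{cor}
{\rm(a)} If $\|g-g_0\|_{\rho_0}\le\eps_0$, then either $-\Delta_g$ is similar to the Laplacian of a Riemannian metric, or there is $\theta>0$ such that, for all large $R$, it has at least $R^{1/2}/C$ eigenvalues with $|\lambda|\le R$ and $|\arg\lambda|\ge\theta$.

{\rm(b)} If $V$ is any analytic function on $M$ which is not real-valued, then $-h^2\Delta_{g_0}+V$ has non-real eigenvalues for all small $h$.
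\end{cor}

The proof also locates the non-real spectrum. Rescaling $h$, we may bring any large energy to $1$, which makes $V$ small. Put
$$
\beta_-(E)=\inf_\gamma\frac{\Im S_\gamma(E)}{\ell_\gamma},\qquad
\beta_+(E)=\sup_\gamma\frac{\Im S_\gamma(E)}{\ell_\gamma}.
$$

\begin{theo}\label{band}
Let $\eps>0$ be small and $\|g-g_0\|_{\rho_0}+\|V\|_{\rho_0}\le\eps^2$. Let $D$ be the disc $|E-1|<\eps$, and $\Sigma=\{E\in D;\ \beta_-(E)\le0\le\beta_+(E)\}$.

{\rm(a)} A compact subset of $D\setminus\Sigma$ contains no eigenvalue of $P_h$ for small $h$.

{\rm(b)} If $g$ is real and $E_*\in\partial\Sigma$, $|E_*-1|\le\eps/2$, then every neighborhood of $E_*$ contains at least $1/(Ch)$ eigenvalues for all small $h$.
\end{theo}

\noindent
{\bf Remarks}.
\begin{enumerate}
\item In contrast with the quadratic case, Jordan blocks cannot occur under (i). The curvature assumption cannot simply be dropped; see Section 5.

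\item The similarity has to be unbounded if $g$ is not real on $M$. Indeed, wave packets at a point where the principal symbol is non-real contradict any bound $\|(P_h-z)^{-1}\|\le C/|\Im z|$. Compare \cite{SK}.

\item Beyond the quadratic case, reality of the spectrum has been studied mainly in dimension one \cite{DDT,Sh}. In higher dimension there are numerical studies \cite{BW}, non-real eigenvalues produced by smooth random perturbations \cite{Sj12}, and spectral asymptotics near invariant tori in dimension two \cite{MS,HSV}. For damped waves, where the imaginary part is of lower order, the spectrum is confined by averages along the flow \cite{Sj00}. We know of no earlier result deducing similarity from reality for a non-integrable flow.

\item The use of a trace formula to produce non-real eigenvalues is due, for twisted Laplacians on hyperbolic surfaces, to Anantharaman \cite{An}; see also \cite{GJ}. A formal trace formula with complex orbits appears in \cite{CLC}. For self-adjoint operators see \cite{CdV,DG} and, for long times, \cite{Moy}. We use the Hadamard parametrix on the universal cover, as in \cite{Be}, but we need an exponentially small error at all distances. The final step follows the scheme of the local rigidity theorem of Guillarmou and Lefeuvre \cite{GL}, and relies on an estimate from \cite{GKL}.

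\item We make no claim about metrics far from the real ones, or about a single value of $h$ when $V$ is not constant.
\end{enumerate}

\noindent
In Section 2 we construct the complex lengths and establish their dynamical properties. Section 3 contains the trace formula and the proof of Theorem \ref{band}. Theorem \ref{main} is proved in Section 4, and Section 5 gives examples. The two appendices contain the uniform estimates on the complex distance and on the Hadamard coefficients.

\section{Complex lengths of closed geodesics}

In Sections 2 and 3, $\rho\le\rho_0$ is an arbitrary fixed radius and $\|\cdot\|=\|\cdot\|_\rho$. Constants may depend on $g_0$ and $\rho$. After multiplying the metrics by a constant, we assume that $\ell_\gamma\ge2$ for all $\gamma$. Let $\wM_\rho$ be the universal cover of $M_\rho$. For $x,y\in\wM_\rho$, we denote by $r=r(x,y)$ the $g_0$--distance between their base points in $\wM$.

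Two elementary facts will be used throughout. Let $\Psi$ be a holomorphic function of $g$ in a ball around $g_0$, with $|\Psi|\le K$. First, if $\Psi$ vanishes for real $g$, it vanishes identically. Identities of Riemannian geometry therefore persist for complex $g$. Second, in the ball of half the radius, Cauchy's inequalities give
\begin{equation}\label{cauchy}
\begin{split}
&|\Psi(g)-\Psi(g_0)|\le CK\|g-g_0\|,\\
&|\Im\Psi(g)|\le CK\|\Im g\|\quad\text{if $\Psi$ is real for real $g$.}
\end{split}
\end{equation}

The following result is proved in Appendix A.

\begin{prop}\label{dist}
There are $\rho',\eps'>0$ such that the squared distance $d_g(x,y)^2$ on $\wM$ extends holomorphically to $x,y\in\wM_{\rho'}$, $\|g-g_0\|<\eps'$. For $r\ge1/2$, the function $d_g$ itself is holomorphic, $|d_g|\le Cr$, and its first derivatives in $x,y$ are uniformly bounded. For real $x,y$ we have $d_g=(1+O(\|g-g_0\|))r$.
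\end{prop}

Let $\varphi_t$ be the geodesic flow of $g_0$ on the unit tangent bundle $SM$, and let $[x,y]$ be the orbit segment from $x$ to $y$.

\begin{prop}\label{F}
There is $\alpha\in(0,1)$, depending only on $g_0$, and a bounded family $F_g\in C^\alpha(SM)$, holomorphic in $g$ near $g_0$, such that $L_\gamma(g)=\int_\gamma F_g$ for real $g$. Moreover, for real $x,y$,
\begin{equation}\label{Fest}
\|\Im F_g\|_{C^\alpha}+\Big|\Im d_g(x,y)-\int_{[x,y]}\Im F_g\Big|\le C\|\Im g\|.
\end{equation}
\end{prop}

\begin{proof}
For real $g,x,y$ and $r\geq1$, the mixed derivative $\partial_x\partial_yd_g$ is given by the inverse of a Jacobi tensor vanishing at $x$. By comparison it is $O(e^{-a_0r})$, where $a_0>0$ depends only on the curvature of $g_0$. For complex $g$ it is $O(1)$. The two-constants theorem, applied to the family $\Re g+\zeta\Im g$ in the half disc $|\zeta|<2$, $\Im\zeta>0$, gives at $\zeta=i$
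$$
|\partial_x\partial_yd_g|\le Ce^{-ar},
$$
with $a>0$ depending only on $g_0$.

Let $x_\xi(t)$ be the geodesic in $\wM$ with initial vector $\xi$, and set
$$
F_g(\xi)=\lim_{T\to\infty}\partial_yd_g\big(x_\xi(-T),x_\xi(0)\big)\cdot\xi .
$$
The limit is reached with an error $O(e^{-aT})$, and is $\Gamma$--invariant. If $\xi,\xi'$ are at a small distance $\delta$, then $x_\xi(-T)$ and $x_{\xi'}(-T)$ are at distance at most $1$ for $T=c\log(1/\delta)$, with $c=c(g_0)$. Hence $|F_g(\xi)-F_g(\xi')|\le C(\delta+e^{-aT})$, which is the H\"older bound.

Differentiating $d_g(x,\cdot)$ along $[x,y]$, we get $d_g(x,y)=\int_{[x,y]}F_g+O(1)$. For real $g$ it follows that $\int_\gamma F_g=\lim_k d_g(x,\gamma^kx)/k=L_\gamma(g)$. Finally, (\ref{Fest}) follows from (\ref{cauchy}).
\end{proof}

This defines $L_\gamma(g)=\int_\gamma F_g$ for complex $g$, and $L_\gamma(g)=(1+O(\|g-g_0\|))\ell_\gamma$. The next result is of a familiar type in ergodic optimization; for (b), compare \cite{BQ}. We put $\sigma=\alpha/(2n)$, and note that $\sigma$ does not depend on $\rho$.

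\begin{prop}\label{closing}
Let $\psi\in C^\alpha(SM)$ be real, and let $\beta=\inf_\gamma\ell_\gamma^{-1}\int_\gamma\psi$.

{\rm(a)} For all $\xi$ and $T\ge0$, we have $\int_0^T\psi(\varphi_t\xi)\,dt\ge\beta T-C\|\psi\|_{C^\alpha}$.

{\rm(b)} If $\beta=0$ and $T\ge T_0$, there is $\gamma$ with $\ell_\gamma\le T$ and $\int_\gamma\psi\le CT^{-\sigma}\|\psi\|_{C^\alpha}$.

The constants $C,T_0$ depend only on $g_0$.
\end{prop}

\begin{proof}
Normalize $\|\psi\|_{C^\alpha}=1$. By the specification property \cite{Bo}, an orbit segment of length $T$ is shadowed by a closed orbit of length $T+O(1)$, at distance $O(e^{-\min(t,T-t)/C})$ at time $t$. The two integrals of $\psi$ differ by $O(1)$, which gives (a).

For (b), take a closed orbit on which $\psi$ has mean at most $1/T$. Averaging over the starting point, we find $\xi$ such that $I(t)=\int_0^t\psi(\varphi_s\xi)\,ds$ satisfies $I(T)\le1$. Applying (a) on $[0,t]$ and on $[t,T]$ gives $|I(t)|\le C$ for $0\le t\le T$.

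Let $t$ run over the multiples of a large constant in $[0,T-1]$. The points $(\varphi_t\xi,I(t))$ lie in a bounded part of the $2n$--dimensional manifold $SM\times\R$. Two of them, with times $t_1<t_2$, are therefore at distance at most $\delta=CT^{-1/(2n)}$. The Anosov closing lemma gives a closed orbit $\gamma$ of length $t_2-t_1+O(\delta)$ which follows the segment at distance $O(\delta e^{-\min(t-t_1,t_2-t)/C})$. Thus $\int_\gamma\psi=I(t_2)-I(t_1)+O(\delta^\alpha)=O(\delta^\alpha)$.
\end{proof}

\section{Trace formula and proof of Theorem \ref{band}}

In this section we assume that
\begin{equation}\label{small}
\|g-g_0\|+\|V\|\le\eps^2,\qquad E\in D=\{|E-1|<\eps\}.
\end{equation}
The constants $c_0,c_1,\dots$ below do not depend on $\eps$, which is taken small compared with them. From (\ref{action}) we get, uniformly in $\gamma$,
\begin{equation}\label{slope}
S_\gamma(E)=\big(E^{1/2}+O(\eps^2)\big)\ell_\gamma,\qquad \partial_ES_\gamma(E)=\big(\tfrac12+O(\eps)\big)\ell_\gamma .
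\end{equation}
Hence $\beta_\pm$ are continuous, and increase with $\Im E$ at a rate between $1/3$ and $2/3$. Replacing $(g,V,E)$ by their conjugates conjugates the spectrum and the actions, so it is enough to study $\beta_-$.

Let $\nu=(E-V)^{1/2}$, and let $g_E=\nu^2g$ be the Jacobi metric, so that $S_\gamma(E)=L_\gamma(g_E)$. A direct computation gives
\begin{equation}\label{conj}
P_h-E=h^2\nu^{\frac{n+2}2}(Q-h^{-2})\nu^{-\frac{n-2}2},\qquad Q=-\Delta_{g_E}+q,
\end{equation}
where $q$ is holomorphic and $\|q\|_{\rho/2}\le1$. Write $d=d_{g_E}$. By Propositions \ref{F} and \ref{closing}(a),
\begin{equation}\label{imd}
\Im d(x,y)\ge\beta_-(E)\,r-C\eps,\qquad x,y\in\wM .
\end{equation}

\medskip\noindent
We now construct a parametrix. Let $Y$ be the $g_E$--gradient of $d$ with respect to $y$, and let $m=\frac14\Delta_{g_E}(d^2)-\frac n2$. The Hadamard coefficients $u_k(x,y)$ are the solutions, regular at $y=x$, of the transport equations in $y$,
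\begin{equation}\label{transport}
(d\,Y+k+m)u_k=-Qu_{k-1},\qquad u_{-1}=0,\quad u_0(x,x)=1 .
\end{equation}
The key estimate, proved in Appendix B, is the following.

\begin{prop}\label{had}
There are $\rho'',A>0$ such that the $u_k$ are holomorphic in $x,y\in\wM_{\rho''}$ and in $(g_E,q)$, with
$$
|u_k(x,y)|\le A^{k+1}k!\,(1+r)^{-k}e^{Ar},\qquad |\log u_0(x,y)|\le A(1+r).
$$
\end{prop}

With $K_\mu$ the modified Bessel function, put
$$
B_k(d)=2(4\pi)^{-n/2}\Big(\frac d{2\lambda}\Big)^\mu K_\mu(\lambda d),\qquad \mu=k+1-\frac n2,\quad \lambda=-\frac ih ,
$$
and $G(x,y)=\sum_{k=0}^Nu_k(x,y)B_k(d)$. On $\wM$ we have
\begin{equation}\label{param}
(Q_y-h^{-2})G=\delta_x+(Qu_N)B_N(d),
\end{equation}
where kernels are taken with respect to the complex volume density $dv_E$ of $g_E$. Indeed, for real data and $\lambda>0$, $B_k$ is the integral of $(4\pi t)^{-n/2}t^ke^{-d^2/4t-\lambda^2t}$ over $t>0$, and (\ref{param}) is the Laplace transform of the usual identity for the heat parametrix. The general case follows by analytic continuation.

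For $\mu\ge1/2$ and $|\arg z|<\pi$, the formula
$$
z^\mu K_\mu(z)=\frac{\sqrt\pi\,2^{-\mu}e^{-z}}{\Gamma(\mu+\frac12)}\int_0^\infty e^{-s}\big(s(2z+s)\big)^{\mu-\frac12}\,ds
$$
gives $|z^\mu K_\mu(z)|\le C^\mu|e^{-z}|(|z|+\mu)^{\mu-1/2}$. Hence, for $n\le k\le1/h$,
\begin{equation}\label{bessel}
|B_k(d)|\le C^{k+1}h^{k+\frac{3-n}2}(1+r)^k|e^{id/h}| .
\end{equation}
For $k<n$, the standard asymptotics of $K_\mu$ give (\ref{bessel}) when $r\ge1$, and the bound $h^{-C}r^{1-n}|e^{id/h}|$ at real points with $r\le1$.

The powers of $1+r$ in (\ref{bessel}) and in Proposition \ref{had} cancel. Choose $N=[c_0/h]$ with $c_0>0$ small, and note that $\partial B_k/\partial(d^2)=-B_{k-1}/4$. We obtain, at real points and for $|a|\le2n$,
\begin{equation}\label{rem}
\big|\partial_y^a\big((Qu_N)B_N\big)\big|\le Ce^{Cr-c_0/(2h)}|e^{id/h}| .
\end{equation}
We also obtain, for $r\ge1$ and $x,y\in\wM_{\rho''}$,
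\begin{equation}\label{far}
G=C_nh^{\frac{3-n}2}d^{\frac{1-n}2}e^{id/h}\big(u_0+O(he^{Cr})\big),
\end{equation}
where $C_n$ stands for nonzero constants depending only on $n$.

\begin{prop}\label{trace}
There is $c_1>0$ and, for small $h$, a meromorphic function $\Phi_h$ on $D$ with the following properties.

{\rm(a)} $P_h$ has $O(h^{-n})$ eigenvalues in $D$. The poles of $\Phi_h$ are simple and are eigenvalues, and
$|\Phi_h(E)|\le h^{-C}\big(1+\operatorname{dist}(E,\Spec P_h)^{-1}\big)$.

{\rm(b)} Let $K\subset\{E\in D;\ \beta_-(E)>0\}$ be compact. For small $h$, $K$ contains no eigenvalue, and for some $R=R(K)$ we have, uniformly on $K$,
$$
\Phi_h(E)=\frac{C_n}h\sum_{\ell_\gamma\le R}e^{iS_\gamma(E)/h}\big(a_\gamma(E)+O(h)\big)+O(e^{-c_1/h}).
$$

{\rm(c)} We have $a_\gamma(E)=E^{-1/2}\tilde a_\gamma(1/E)$, where $\tilde a_\gamma(t)$ is holomorphic for $|t|<2$. If $\ell_\gamma\|\Im g\|\le c_1$, then $\Re\tilde a_\gamma(0)>0$.
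\end{prop}

\begin{proof}
Since $(1-\Delta_{g_0})^{-n}$ is of trace class, the trace norm of an operator on $M$ is controlled by $2n$ derivatives of its kernel in $y$.

(a) Let $\chi\in C_0^\infty(\R)$ equal $1$ near $0$. Let $G_{\rm loc}$ be the operator on $M$ with kernel $\chi(r/h)G$, and put $Z(E)=h^{-2}\nu^{\frac{n-2}2}G_{\rm loc}\nu^{-\frac{n+2}2}$. Then $(P_h-E)Z=1+R_0$, where $Z$ and $R_0$ are holomorphic in $E\in D$. As $|e^{id/h}|\le C$ on the support of the kernel, $\|Z\|+\|R_0\|_{\rm tr}\le h^{-C}$. We define
$$
\Theta=(P_h-E)^{-1}-Z=-(P_h-E)^{-1}R_0,\qquad \Phi_h(E)=\operatorname{tr}\Theta .
$$
The operator $J=(P_h+1)^{-1}$ is uniformly bounded from $L^2$ to the semiclassical Sobolev space $H^2_h$. Hence $\|J^n\|_{\rm tr}=O(h^{-n})$, and the eigenvalues $E_j$ of $P_h$ satisfy $\sum|E_j+1|^{-n}=O(h^{-n})$. Iterating $\Theta=J((E+1)\Theta-R_0)$, we get
$$
\Theta=(E+1)^nJ^n\big((P_h-E)^{-1}-Z\big)-\sum_{j<n}(E+1)^jJ^{j+1}R_0 .
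$$
By Lidskii's theorem, $\Phi_h$ differs from $\sum_j(E+1)^n(E_j+1)^{-n}(E_j-E)^{-1}$ by a holomorphic function which is $O(h^{-C})$. This proves (a).

(b) Let $\beta=\min_K\beta_->0$. The number of points of a $\Gamma$--orbit in a ball grows at most exponentially with the radius. So (\ref{imd}) and (\ref{far}) show that, for small $h$, the kernel $\sum_{\gamma\in\Gamma}G(x,\gamma y)$ defines an operator $\mathbf G$ on $M$ with $\|\mathbf G\|\le h^{-C}e^{C\eps/h}$. By (\ref{param}) and (\ref{rem}),
$$
(Q-h^{-2})\mathbf G=1+R_1,\qquad \|R_1\|_{\rm tr}\le Ce^{-(c_0/2-C\eps)/h}.
$$
The operator $Q-h^{-2}$ is thus surjective. Having index zero, it is invertible, and its inverse differs from $\mathbf G$ by $O(e^{-c_0/(3h)})$ in trace norm. In particular $K$ contains no eigenvalue.

The term $\gamma=1$ of $\mathbf G-G_{\rm loc}$ vanishes near the diagonal. Grouping the other terms in conjugacy classes, we obtain
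\begin{equation}\label{selberg}
\Phi_h(E)=h^{-2}\sum_{\gamma}\int_{\wM/\Gamma_\gamma}G(x,\gamma x)\,\nu^{-2}\,dv_E+O(e^{-c_0/(4h)}),
\end{equation}
where $\Gamma_\gamma$ is the cyclic centralizer of $\gamma$. By (\ref{imd}), the classes with $\ell_\gamma>R$ contribute $O(e^{-1/h})$ in total, if $R$ is large.

Fix one of the remaining classes. The phase in (\ref{selberg}) is $X(x)=d(x,\gamma x)$. Let $X_0$ be the same function for $g_0$. Uniformly in $\gamma$, the derivatives of $X$ of positive order are bounded in a fixed tube, and those of $X-X_0$ are $O(\eps)$. Use Fermi coordinates $(s,w)$, $w\in\R^{n-1}$, along the $g_0$--axis of $\gamma$. The function $X_0$ is convex and is minimal on the axis. By the second variation formula and the negativity of the curvature, $\partial_w^2X_0\ge1/C$ there, uniformly in $\gamma$. This has two consequences.

First, the derivative of $X_0$ along the geodesics normal to the axis is at least $|w|/(C\langle w\rangle)$, where $\langle w\rangle=(1+|w|^2)^{1/2}$. Second, for each real $s$, $w\mapsto X(s,w)$ has a unique complex critical point $w_c(s)=O(\eps)$ near $0$. The critical value is $S_\gamma(E)$. This is clear for real data very close to $g_0$, when $(s,w_c(s))$ describes the perturbed axis, and follows in general by analytic continuation.

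Fix small constants $0<\delta_0\ll\tau\ll1$, independent of $\gamma$ and $\eps$. Keeping $s$ real, deform the contour of integration to
$$
w\longmapsto\big(1+i\tau/\langle w\rangle\big)w+\chi_0(|w|)\,w_c(s),
$$
where $\chi_0=1$ on $[0,\delta_0]$ and $\chi_0=0$ beyond $2\delta_0$. The first term moves each point by an imaginary time at most $\tau$ along a normal geodesic. The deformation is thus $\Gamma_\gamma$--invariant, stays in $\wM_{\rho''}$, and has bounded differential. Stokes' formula applies, since the integrand is $O(h^{-C}e^{CX_0-(\beta X_0-C)/h})$ during the deformation. On the new contour, Taylor's formula and (\ref{imd}) give
\begin{align*}
\Im(X-S_\gamma)&\ge(\tau/C-C\eps-C\delta_0)|w|^2\ge \tau|w|^2/(2C),&&|w|\le\delta_0,\\
\Im X&\ge\beta X_0-C\eps+(\tau/C-C\tau^2)|w|^2/\langle w\rangle^2\ge\beta X_0+2c_1,&&|w|\ge\delta_0,
\end{align*}
for a suitable $c_1>0$. The second region contributes $O(e^{-c_1/h})$. In the first one, Laplace's method in $w$ and (\ref{far}) give the term stated in (b), with
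\begin{equation}\label{amp}
a_\gamma(E)=\int_0^{\ell_\gamma^\#}\Big[u_0\,X^{\frac{1-n}2}(\det\partial_w^2X)^{-\frac12}\,\nu^{-2}(\det g_E)^{\frac12}\Big]_{w=w_c(s)}\,ds .
\end{equation}
Here $\ell_\gamma^\#$ is the primitive length.

(c) Multiplying $\nu$ by a constant $z$ multiplies (\ref{amp}) by $z^{-1}$. Hence $a_\gamma(E)=E^{-1/2}\tilde a_\gamma(1/E)$, where $\tilde a_\gamma(t)$ is the amplitude at energy $1$ for the potential $tV$. For $t=0$, the logarithm of the integrand in (\ref{amp}) is holomorphic in $g$, real for real $g$, and $O(\ell_\gamma)$. By (\ref{cauchy}), the argument of the integrand is $O(\ell_\gamma\|\Im g\|)$. This gives (c), after decreasing $c_1$.
\end{proof}

We next show that a closed orbit with nearly real action, at the edge of $\Sigma$, forces eigenvalues to appear. The bound on its length serves to exclude cancellations between orbits with equal actions.

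\begin{prop}\label{lower}
There is $c_2>0$ with the following property. Let $|E_*-1|\le\eps/2$, $\beta_-(E_*)=0$, and $0<\delta\le\eps/5$. Suppose that, for some $T\geq1$ and some class $\gamma_0$,
$$
\ell_{\gamma_0}\le T,\qquad T\|\Im g\|\le c_2,\qquad \Im S_{\gamma_0}(E_*)\le c_2\delta .
$$
Then the disc $D(E_*,2\delta)$ contains at least $1/(Ch)$ eigenvalues for all small $h$, where $C$ may depend on all the data.
\end{prop}

\begin{proof}
By Proposition \ref{trace}(a), we can choose $\delta'\in[\delta,2\delta]$ such that the circle $|E-E_*|=\delta'$ is at distance at least $h^{n+1}$ from the spectrum. Let $N_h$ be the number of distinct eigenvalues inside it, and let $b_h$ be the Blaschke product of that disc with these zeros. Then $b_h\Phi_h$ is holomorphic in the disc, and is $O(h^{-C})$ on the circle. On the arc $\Im(E-E_*)\ge\delta'/2$ we have $\beta_-\ge\delta/5$ by (\ref{slope}), so $|\Phi_h|\le e^{-\delta/(6h)}$ there by Proposition \ref{trace}(b). The two-constants theorem gives an absolute constant $c_3>0$ such that, for small $h$,
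\begin{equation}\label{two}
|b_h\Phi_h|\le e^{-c_3\delta/h}\quad\text{on }D(E_*,\delta/2).
\end{equation}

Take $c_2=\min(c_1/6,\,c_3/3,\,1/4)$ and $E_1=E_*+ic_2\delta/T$. For $E$ near $E_1$, (\ref{slope}) gives
$$
\beta_-(E)\ge c_2\delta/(3T),\qquad \Im S_{\gamma_0}(E)<2c_2\delta .
$$
Consequently, the classes minimizing $\Im S_\gamma(E)$ satisfy $\ell_\gamma\le6T$.

By (\ref{action}), a difference $S_\gamma-S_{\gamma'}$ is $E^{1/2}$ times a holomorphic function of $1/E$ in the disc $|1/E|<2$. It cannot be a nonzero constant. So, unless $S_\gamma\equiv S_{\gamma'}$, the set where $\Im S_\gamma=\Im S_{\gamma'}$ is nowhere dense. There is therefore a small closed disc $\omega$ near $E_1$ on which one function $S$ among the $S_\gamma$ has strictly smaller imaginary part than all the different ones.

The sum of the $a_\gamma$ with $S_\gamma\equiv S$ is not identically zero, since $\Re\tilde a_\gamma(0)>0$ for each of these classes. Shrinking $\omega$, we may assume that this sum has no zero there. Proposition \ref{trace}(b) now gives $|\Phi_h|\ge e^{-2c_2\delta/h}$ on $\omega$, and (\ref{two}) gives $\log|b_h|\le-c_2\delta/h$ on $\omega$. On the other hand, the mean of $\log|b_h|$ over $\omega$ is at least $-C_\omega N_h$. Hence $N_h\ge c_2\delta/(C_\omega h)$.
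\end{proof}

Theorem \ref{band}(a) is contained in Proposition \ref{trace}(b) and its conjugate. For Theorem \ref{band}(b), we may assume that $\beta_-(E_*)=0$. Proposition \ref{closing}(b), applied to $\psi=\Im F_{g_{E_*}}$, gives classes with $\Im S_{\gamma}(E_*)$ arbitrarily small. Since $\Im g=0$, Proposition \ref{lower} applies for every small $\delta$.

\section{Similarity transformation and proof of Theorem \ref{main}}

We first select a deformation of $M$ on which the imaginary part of the metric is divergence free.

\begin{prop}\label{gauge}
Let $\|g-g_0\|_{\rho_0}$ be small. In a fixed $C^{2,1/2}$--neighborhood of $0$ there is a unique real vector field $v$ such that $g'=\phi_v^*g$ satisfies
$$
\operatorname{div}_{\Re g'}\Im g'=0 .
$$
It is analytic, and $\|v\|_{2\rho_1}+\|g'-g_0\|_{\rho_1}\le C\|g-g_0\|_{\rho_0}$, with $\rho_1>0$ and $C$ independent of $g$.
\end{prop}

\begin{proof}
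Allow the metric used in the definition of $\phi_v$ to be any real analytic $\hat g$ near $g_0$. The left hand side of the equation is a real analytic map of $(v,g,\hat g)$ with values in $C^{0,1/2}$, where $v\in C^{2,1/2}$ and the metrics carry the norm $\|\cdot\|_{\rho_0/2}$. Its differential in $v$ at $(0,g_0,g_0)$ is $v\mapsto\operatorname{div}_{g_0}\mathcal L_vg_0$. This operator is elliptic and formally self-adjoint. Its kernel consists of the Killing fields, so it is trivial in negative curvature. The implicit function theorem gives a unique small solution $v(g,\hat g)$, analytic in the parameters and vanishing when $g=\hat g$.

To prove that $v=v(g,g_0)$ is uniformly analytic, we use the parameter trick of \cite{Ang}. Choose analytic vector fields $Z_1,\dots,Z_p$ spanning $TM$, for instance gradients of eigenfunctions of $\Delta_{g_0}$. Put $\psi_t(x)=\exp_x(\sum t_jZ_j(x))$. By uniqueness, for small real $t$,
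$$
\psi_t^*v=v(\psi_t^*g,\psi_t^*g_0).
$$
The right hand side extends holomorphically to a fixed complex ball in $t$. It is $O(\|g-g_0\|_{\rho_0})$ there, since it vanishes when $g=g_0$. For each $x$, the map $t\mapsto\psi_t(x)$ is a submersion at $0$, and the stated bounds follow.
\end{proof}

\begin{prop}\label{sim}
Let $V'=\phi_v^*V$. The operators $P_h$ and $P_h'=-h^2\Delta_{g'}+V'$ are similar, by a map independent of $h$, and they have the same actions.
\end{prop}

\begin{proof}
$P_h$ extends to a holomorphic differential operator on $M_{\rho_0}$, whose restriction to $M_v$ is identified with $P_h'$ by $\phi_v$. Fix a small $\rho_*>0$ independent of $g$. We may assume that $\|v\|_{C^1}<\rho_*$.

For $v_1=0$ or $v_1=v$, consider the tubes
$$
\{\exp_x(iw);\ |w-v_1(x)|<t\},\qquad 0<t\le2\rho_* .
$$
At a boundary point, the holomorphic differential of $|w-v_1(x)|^2$ is the covector $-i(w-v_1(x))$, up to a relative error $O(\rho_*)$. The boundaries are therefore non-characteristic for $P_h$.

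A generalized eigenfunction on $M$ or on $M_v$ is analytic, by ellipticity, so it extends to one of these tubes. By Zerner's theorem, a holomorphic solution of a linear holomorphic differential equation extends across a non-characteristic $C^1$ boundary \cite[Theorem 9.4.7]{Ho}. The eigenfunction thus extends to the tube with $t=2\rho_*$, which contains $M_{\rho_*}$.

Let $\mathcal S_1$ and $\mathcal S_2$ consist of the functions $u|_M$ and $u\circ\phi_v$ respectively, with $u$ holomorphic in $M_{\rho_*}$. Both $M$ and $M_v$ are sets of uniqueness, so $S:u|_M\mapsto u\circ\phi_v$ is a bijection. It has all the required properties.

Finally, for $|\zeta|<2$, let $\phi^\zeta(x)=\exp_x(\zeta v(x))$. The identity $L_\gamma((\phi^\zeta)^*\tilde g)=L_\gamma(\tilde g)$ holds for real $\zeta$ and real $\tilde g$ near $g_0$. It extends analytically to $\zeta=i$ and $\tilde g=(1-V/E)g$.
\end{proof}

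We also need a stability estimate for the X-ray transform, uniform in the metric. For a real metric $g_1$ and a real symmetric $2$--tensor $f$, let $\|I^{g_1}f\|_\infty$ be the supremum, over the closed $g_1$--geodesics, of the absolute value of the mean of $u(x,\xi)=f_x(\xi,\xi)$.

\begin{prop}\label{stab}
For all real $g_1$ in a $C^\infty$--neighborhood of $g_0$, and all smooth real $f$ with $\operatorname{div}_{g_1}f=0$,
$$
\|f\|_{H^{-1/2}}^2\le C\,\|I^{g_1}f\|_\infty^{1/2}\,\|f\|_{C^1}^{3/2}.
$$
\end{prop}

\begin{proof}
Normalize $\|f\|_{C^1}=1$, and put $b=\|I^{g_1}f\|_\infty$. Let $\bar u$ be the Liouville mean of $u$, and let $\operatorname{Var}$ be the asymptotic variance of $u-\bar u$ under the geodesic flow of $g_1$. Lemma 2.2 of \cite{GKL} states that
$$
\|f\|_{H^{-1/2}}^2\le C(\operatorname{Var}+\bar u^2),
$$
uniformly for $g_1$ near $g_0$. Measures on closed orbits are dense among the invariant probability measures. So $|\int u\,d\mu|\le b$ for each invariant probability measure $\mu$, and in particular $|\bar u|\le b$.

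Let $J^u$ be the infinitesimal unstable Jacobian, and let $p(t)$ be the pressure of $-J^u+tu$. We have $p(0)=0$ and $p''(0)=\operatorname{Var}$; see \cite{PP}. The variational principle gives $p(t)\le b|t|$.

Moreover, $|p'''(t)|\le C$ for $|t|\le1/C$, uniformly in $g_1$ and $f$. Indeed, by structural stability \cite{LMM,Co}, we may pull everything back to the flow of $g_0$. In a fixed H\"older space, the time change $a$ is then close to $1$, $J^u$ is close to the unstable Jacobian of $g_0$, and $u$ is bounded. The number $p(t)$ solves $\mathbf P\big(a(-J^u+tu-p)\big)=0$, where $\mathbf P$ is the pressure for $g_0$. Since $\mathbf P$ is analytic on that H\"older space \cite{PP}, the bound follows from the implicit function theorem.

Expanding $p(t)+p(-t)$, we obtain $t^2\operatorname{Var}\le2bt+Ct^3$ for $0<t\le1/C$. Optimizing in $t$ gives $\operatorname{Var}\le Cb^{1/2}$.
\end{proof}

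\medskip\noindent
We can now prove Theorem \ref{main}. The constants are chosen in the following order. The exponent $\sigma$ and the radius $\rho_1$ have already been fixed. Take $\vartheta<1$ with $\vartheta(1+\sigma/4)>1$. Then take $\rho<\rho_1$ so small that
\begin{equation}\label{interp}
\|f\|_\rho\le C\|f\|_{H^{-1/2}}^\vartheta\|f\|_{\rho_1}^{1-\vartheta}
\end{equation}
for all holomorphic tensors $f$. This is possible, by the two-constants theorem and by interpolation between $H^{-1/2}$ and a Sobolev space of high order. We use Sections 2 and 3 with this $\rho$, which determines $\eps$. Finally we take $\eps_0$ small.

By Proposition \ref{sim}, we may replace $(g,V)$ by $(g',V')$. Thus
$$
g=g_1+if,\qquad \operatorname{div}_{g_1}f=0,\qquad \eta:=\|f\|_\rho\le C\eps_0 .
$$
By the uniqueness in Proposition \ref{gauge}, the field in (iv) can only be the one constructed there. So (iv) now says that $f=0$ and that $V$ is real. Clearly (iv) implies (ii) and (iii), and (ii) implies (i). In turn, (i) implies
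\begin{equation}\label{few}
\liminf_{h\to0}\,h\,\#(K\cap\Spec P_h)=0\quad\text{for every compact }K\subset\C\setminus\R .
\end{equation}
It remains to prove that each of (iii) and (\ref{few}) implies (iv). This will also give the last assertion of the theorem. Both hypotheses are preserved when $P_h$ is divided by a large constant and $h$ is rescaled, so we may make $V$ as small as we please.

\medskip\noindent
{\it The lengths are real to higher order.} Suppose that $\eta>0$. We claim that
\begin{equation}\label{super}
|\Im L_\gamma(g)|\le C\eta^{1+\sigma}\ell_\gamma\quad\text{for all }\gamma .
\end{equation}
Under (iii) the left hand side vanishes, as one sees by letting $E\to\infty$.

Assume (\ref{few}), and arrange that $\|V\|_\rho\le\eta^2$. Suppose that $b:=-\beta_-(1)$ is positive. By (\ref{Fest}), $b\le C\eta$. By (\ref{slope}), there is a point $E_*=1+it$, with $3b/2\le t\le3b$, such that $\beta_-(E_*)=0$. The function $\psi=\Im F_{g_{E_*}}$ has H\"older norm $O(\eta)$. Proposition \ref{closing}(b), with $T=c_2/\eta$, gives a class $\gamma_0$ with
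$$
\ell_{\gamma_0}\le T,\qquad \Im S_{\gamma_0}(E_*)\le C\eta^{1+\sigma}.
$$
Take $\delta=t/3$, so that the closed disc of center $E_*$ and radius $2\delta$ avoids the real axis. If we had $C\eta^{1+\sigma}\le c_2\delta$, Proposition \ref{lower} would contradict (\ref{few}). Hence $b\le C\eta^{1+\sigma}$.

By conjugation, also $\beta_+(1)\le C\eta^{1+\sigma}$. Since $S_\gamma(1)=L_\gamma(g)+O(\eta^2\ell_\gamma)$, this proves (\ref{super}).

\medskip\noindent
{\it The metric is real.} The function $\zeta\mapsto L_\gamma(g_1+\zeta f)/\ell_\gamma$ is holomorphic and bounded for $|\zeta|\le1/(C\eta)$. By the first variation formula,
$$
\Im L_\gamma(g)=\frac12\int f(\dot x,\dot x)\,dt+O(\eta^2\ell_\gamma),
$$
where the integral is over the closed $g_1$--geodesic in the class $\gamma$. Thus (\ref{super}) gives $\|I^{g_1}f\|_\infty\le C\eta^{1+\sigma}$. As $\|f\|_{C^1}\le C\eta$, Proposition \ref{stab} yields $\|f\|_{H^{-1/2}}\le C\eta^{1+\sigma/4}$. By (\ref{interp}),
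$$
\eta\le C\eta^{\vartheta(1+\sigma/4)} .
$$
The exponent is greater than $1$, so this is impossible if $\eps_0$ is small enough. Hence $\eta=0$, and $g$ is real.

\medskip\noindent
{\it The potential is real.} Rescale so that (\ref{small}) holds. We claim that all the $S_\gamma(E)$ are real for $E$ in some real interval. Under (iii) there is nothing to prove. Under (\ref{few}), let $E$ be real and close to $1$, and suppose that $\beta_-(E)<0$. Then $\beta_-(E_*)=0$ at some $E_*=E+it$ with $0<t\le C\eps^2$. This is a non-real point of $\partial\Sigma$, and Theorem \ref{band}(b), whose proof applies with the radius $\rho$, contradicts (\ref{few}). So $\beta_-(E)\ge0$, and likewise $\beta_+(E)\le0$. This proves the claim.

The holomorphic function $t\mapsto L_\gamma((1-tV)g)$, $|t|<2$, is therefore real on an interval, and hence on all of $(-2,2)$. Its derivative at $0$ is $-\frac12\int V$, integrated along the closed $g$--geodesic in the class $\gamma$. So $\Im V$ has integral zero along every closed geodesic of the negatively curved metric $g$. A smooth function with this property vanishes \cite{GK,CS}. This proves (iv) and completes the proof of Theorem \ref{mainlabel}.
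\makeatletter\protected@write\@auxout{}{\string\newlabel{mainlabel}{{1.1}{1}}}\makeatother

\section{Examples: $\mathcal{PT}$--symmetric potentials}

Suppose that $(M,g_0)$ has an isometric involution $\kappa$, as hyperbolic surfaces of genus two do. Let $W\ne0$ be real analytic and real-valued, with $W\circ\kappa=-W$. The operator
$$
-h^2\Delta_{g_0}+itW,\qquad t>0,
$$
is $\mathcal{PT}$--symmetric. By Corollary \ref{cor}(b), however small $t$ is, it has non-real eigenvalues for all small $h$. For small $t$, expanding (\ref{action}) shows that the two edges of $\Sigma$ meet the line $\Re E=1$ at
$$
\Im E=\pm\,t\,\sup_\gamma\frac1{\ell_\gamma}\int_\gamma W+O(t^2).
$$
The supremum is positive, by \cite{GK,CS} and the oddness of $W$. By Theorem \ref{band}, both edges are approached by eigenvalues.

Negative curvature is essential here. On the flat torus $(\R/2\pi\mathbf Z)^n$, consider the $\mathcal{PT}$--symmetric operator $-h^2\Delta+te^{ix_1}$, $t\neq0$ real, of the type studied in \cite{Ga}. The Fourier coefficients of an eigenfunction satisfy
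$$
t\,c_{k-e_1}=(\lambda-h^2|k|^2)c_k .
$$
If $\lambda$ is not of the form $h^2|k|^2$, a nonzero solution is unbounded as $k_1\to-\infty$. So the spectrum is real for all $h$ and $t$.

Now restrict to functions of $x_1$. The eigenvalue $h^2$ has algebraic multiplicity two, by continuity from $t=0$. The recursion forces $c_k=0$ for $k_1\le0$, so its geometric multiplicity is one. Thus (i) holds, while (ii) fails.

\appendix
\section{The complex distance}

We prove Proposition \ref{dist}. For $r\le5$ we have $d_g^2=g_x(w,w)$, where $y=\exp_x^gw$. Since $\exp_x^{g_0}$ is a diffeomorphism of $T_x\wM$ onto $\wM$, the assertions follow in this range from the implicit function theorem and compactness.

Let $x_0,y_0$ be real points at distance $b_0\ge1$. Take Fermi coordinates $(s,w)$, defined by a parallel frame along the $g_0$--geodesic through these points, with $x_0=(0,0)$ and $y_0=(b_0,0)$. By compactness of the frame bundle of $M$, these coordinates extend holomorphically, with uniform bounds, to a region $|\Im s|+|w|<1/C$.

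The $g$--length of a graph $w=w(s)$ is $\int\mathcal L(s,w,w')\,ds$, where $\mathcal L$ is holomorphic for small $w,w'$. For $g=g_0$,
$$
\mathcal L=1+\tfrac12\big(w'\cdot w'+K(s)w\cdot w\big)+O(|w|^3+|w'|^3).
$$
Here $-K(s)$ is the curvature matrix, so $K(s)\ge\kappa_0>0$ for real $s$. The Euler--Lagrange equation for $g$ is
\begin{equation}\label{EL}
w''=K(s)w+\mathcal N(s,w,w'),
\end{equation}
where $\mathcal N=O(\eps'+|w|^2+|w'|^2)$, and the derivatives of $\mathcal N$ in $w,w'$ are $O(\eps'+|w|+|w'|)$.

Consider first the linear equation $w''=K(t)w+f$ on the real interval $[0,b_0]$. We have $\frac12(|w|^2)''\ge\kappa_0|w|^2-|f||w|$, so $|w|\le\|f\|_\infty/\kappa_0$ at an interior maximum of $|w|$. The Dirichlet problem is therefore uniquely solvable, with
$$
\|w\|_{C^2}\le C\big(\|f\|_\infty+|w(0)|+|w(b_0)|\big),
$$
where $C$ does not depend on $b_0$.

Now let $x=(a,w_a)$ and $y=(b,w_b)$ be complex points within distance $O(\rho')$ of $x_0$ and $y_0$. Parametrize the segment from $a$ to $b$ by $s=a+t(b-a)/b_0$. Then $s-t$ and $ds/dt-1$ are $O(\rho')$, and (\ref{EL}) becomes a small perturbation of the linear equation. The contraction principle gives a unique small solution joining $x$ to $y$. It is $O(\rho'+\eps')$ in $C^1$, and depends holomorphically on $(x,y,g)$.

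Define $d_g(x,y)$ as $\int\mathcal L\,ds$ along this solution. It is $O(b_0)$. Its first derivatives in $x,y$ are given by the boundary terms of the first variation, so they are bounded. For real data the solution is the unique $g$--geodesic from $x$ to $y$, and $d_g$ is the distance. The local extensions thus agree on overlaps. The last assertion of the proposition follows from (\ref{cauchy}).

\section{Hadamard coefficients at large distances}

We prove Proposition \ref{had}, writing $g$ for $g_E$.

\medskip\noindent
{\it Bounded distances.} This case is classical. In normal coordinates at $x$, the function $u_0$ is holomorphic and nonvanishing in a fixed convex complex neighborhood $U$ of the real ball of radius $6$. The functions $v_k=u_k/u_0$ satisfy
$$
v_k(w)=-\int_0^1t^{k-1}\big(u_0^{-1}Qu_0\,v_{k-1}\big)(tw)\,dt .
$$
We claim that $\sup_{\theta U}|v_k|\le C^kk!\,(1-\theta)^{-2k}$ for $0<\theta<1$. In the induction step, Cauchy's inequalities at distance $(1-\theta)/(Ck)$ lose a factor $Ck^2(1-\theta)^{-2}$, and the integral gains a factor $1/k$. This proves the claim, and the proposition for $r\le4$.

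\medskip\noindent
{\it An invariant domain.} Use the Fermi coordinates $y=(s,w)$ of Appendix A along an arbitrary real geodesic. Let $\delta>0$ be small, and assume that $|x|\le\delta^2$ and $\|g-g_0\|\le\delta^2$. Put
$$
\varrho=\big((\Im s)^2+|w|^2\big)^{1/2},\qquad \Omega=\{\Re s>1,\ \varrho<\delta\}.
$$
By Proposition \ref{dist} and Taylor's formula, we have on $\Omega$
$$
Y=Y_s(\partial_s+p\cdot\partial_w),\qquad Y_s=1+O(\delta),\qquad p=H(\Re s)w+O(\delta^2).
$$
Here $H(s)$ is the normal Hessian at $(s,0)$ of the $g_0$--distance from the origin. By comparison, $H\ge\kappa_0^{1/2}$. We also have $d=(1+O(\delta))\Re s$.

Consider the curves $y_t$, $t\geq0$, defined by
$$
\dot y=-(1+i\Im s)\,Y/Y_s .
$$
They lie in complex integral curves of $Y$. Along them, $\Re s$ decreases at unit speed, and $\frac{d}{dt}|d|=-1+O(\delta)$ since $Yd=1$. Moreover,
$$
\varrho\dot\varrho\le-\varrho^2/C+C\delta^2\varrho .
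$$
Fix $\delta$ so small that $\dot\varrho$ is at most a negative constant where $\varrho\ge\delta/4$. Constants may depend on $\delta$ from now on. The curves stay in $\Omega$ as long as $\Re s>1$.

The transport equation (\ref{transport}) can be written
$$
(Y+m/d)(d^ku_k)=-d^{k-1}Qu_{k-1},
$$
and $m/d=\frac12(\Delta_gd+(1-n)/d)$ is bounded. Integrate it along $y_t$, up to the time $t_1=\Re s-2$. By Cauchy's theorem, the result is unchanged by small deformations of the path inside its complex integral curve. This extends $u_k$ holomorphically to $\Omega$, by induction on $k$. For $k=0$ we get $|\log u_0|\le C\Re s$. For $k\ge1$ and $\Re s>3$ we get, with a fixed $A_1$,
\begin{equation}\label{gron}
|d^ku_k|(y)\le e^{A_1t_1}|d^ku_k|(y_{t_1})+2\int_0^{t_1}e^{A_1t}\,|d^{k-1}Qu_{k-1}|(y_t)\,dt .
\end{equation}

\medskip\noindent
{\it The induction.} Let $\omega(\varrho)$ be a smooth, positive, nonincreasing function on $[0,\delta)$, constant for $\varrho\le\delta/4$ and equal to $\delta-\varrho$ near $\varrho=\delta$. Put
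$$
\Lambda=\frac{|d|}{(1+|d|)\,\omega}.
$$
Then $\Lambda\asymp1/\omega$, and along the curves $y_t$,
\begin{equation}\label{decay}
-\dot\Lambda/\Lambda\ge\big(|d|^{-2}+|\omega'|/\omega\big)/C .
\end{equation}
With $A_2=A_1+1$, we claim that for a large $A$,
\begin{equation}\label{claim}
|d^ku_k|\le A^{k+1}k!\,e^{A_2\Re s}\Lambda^k\quad\text{on }\Omega .
\end{equation}
This holds for $k=0$. It holds for all $k$ when $\Re s\le3$, by the case of bounded distances.

Assume (\ref{claim}) for $k-1$. At a point with $\Re s\ge2$, consider the ball of radius $R$, where
$$
R^{-1}=C_1\big(k/|d|+k|\omega'|/\omega+(k/\omega)^{1/2}\big).
$$
If $C_1$ is large, this ball lies in $\Omega$. On it, $|d|$ varies by $O(R)$ and $\omega$ varies by $O(|\omega'|R+R^2)$. Hence $(1+|d|)\omega$ changes by a factor between $1-1/(2k)$ and $1+1/(2k)$, and the bound for $u_{k-1}$ changes by a bounded factor. Cauchy's inequalities, together with $\Lambda\asymp1/\omega$, give
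$$
|d^{k-1}Qu_{k-1}|\le CA^k(k-1)!\,e^{A_2\Re s}\Lambda^k\Big(\frac{k^2}{|d|^2}+\frac{k^2|\omega'|}\omega+k\Big).
$$
By (\ref{decay}), the integral in (\ref{gron}) is then at most
$$
CA^kk!\,e^{A_2\Re s}\int_0^{t_1}e^{-t}\Big(-\frac d{dt}\Lambda(y_t)^k+\Lambda(y_t)^k\Big)dt\le CA^kk!\,e^{A_2\Re s}\Lambda(y)^k,
$$
since $\Lambda(y_t)$ decreases. The first term in (\ref{gron}) is at most $C^{k+1}k!\,e^{A_1\Re s}$, and $\Lambda$ is bounded below. None of the constants $C$ depends on $A$ or $k$. So (\ref{claim}) follows if $A$ is large enough.

In the region $\varrho\le\delta/4$, the function $\omega$ is constant, and (\ref{claim}) is the required bound on $u_k$, with a larger $A$. As the geodesic was arbitrary, we have covered a fixed complex neighborhood of every pair of real points. The local extensions agree on overlaps, since they agree for real data. This proves Proposition \ref{had}.

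\end{document}
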